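\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\Knots}{\mathcal K}
\newcommand{\VV}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathsf T}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\m}{\mathbf m}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

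\title{Embedding calculus and grope cobordism beyond finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gusarov and Habiro proved that two classical knots are $n$-equivalent exactly when they share all Vassiliev invariants of type $<n$. We settle negatively the problem of extending this to all $3$-manifolds, and show that \emph{no larger type repairs it}. In a punctured $3$-manifold with non-trivial fundamental group, and for every $k$, we find long knots which share all Vassiliev invariants of type $\leq k$, with arbitrary coefficients, but are separated by one fixed invariant of embedding calculus. This invariant is $ev_3$, or $ev_9$ if the group is cyclic of order at most five. Thus, unlike in the classical case, \emph{embedding calculus invariants are not of finite type}.

The construction works in every reducible $3$-manifold, for arcs with both ends on one boundary component. For round knots the answer is complete: \emph{the Gusarov--Habiro theorem holds in a compact oriented $3$-manifold if and only if the manifold is simply connected}.
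\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $M$ be a compact connected oriented $3$-manifold with boundary and $U\colon I\hookrightarrow M$ a neat arc. The space of long knots in $M$ is
\[
\Knots(M)=\{\,K\colon I\hookrightarrow M\mid K=U\text{ near }\partial I\,\}.
\]
Its set of components $\KK(M)$ can be approximated in three ways.

The first is \emph{linear} \cite{Va}. Resolutions of singular knots with $k$ double points span a subgroup $\VV_k\subseteq\Z[\KK(M)]$. We write $K\approx_kK'$ if $K-K'\in\VV_{k+1}$. This means that every Vassiliev invariant of type $\leq k$, with values in any abelian group, agrees on $K$ and $K'$.

The second is \emph{geometric} \cite{Gu,Ha,CT}. The relation $\sim_n$ of $n$-equivalence is generated by surgeries on tree claspers with $n+1$ leaves, or equivalently by capped grope cobordisms of degree $n$.

The third is \emph{homotopical} \cite{We,GW}. Embedding calculus provides a tower of spaces $\T_n(M)$ and evaluation maps $\ev_n\colon\Knots(M)\to\T_n(M)$.

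If $K\sim_nK'$, then $K\approx_{n-1}K'$ by \cite{Ha}, and $\pi_0\ev_n(K)=\pi_0\ev_n(K')$ by a theorem of Kosanovi\'c \cite[\S1.3]{Ko}. For $M=I^3$ the theorem of Gusarov and Habiro \cite{Gu}, \cite[Thm.~6.18]{Ha} reverses the first implication. This is the bridge between embedding calculus and Vassiliev theory. It is the reason that $\pi_0\ev_n$ is of finite type for classical knots \cite{BCKS}, and it allows the universality conjecture of \cite{BCSS} to be read as a statement about gropes. For other manifolds the following is recorded as open in \cite[\S1.3 and App.~C]{Ko}, with reference to \cite[\S6]{Ha}.

\begin{problem}\label{problem}
Does $K\approx_{n-1}K'$ imply $K\sim_nK'$ in every oriented $3$-manifold?
\end{problem}

We show that it does not, even if $n-1$ is replaced by an arbitrary function of $n$ and $M$. For a compact connected oriented $3$-manifold $N$ with $\pi_1N\neq1$ put
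\[
n(N)=\begin{cases}9,&\text{if $\pi_1N$ is cyclic of order at most $5$},\\3,&\text{otherwise}.\end{cases}
\]

\begin{theorem}\label{thm:long}
Let $M=M_1\#N$, where $\pi_1N\neq1$ and both ends of $U$ lie on one component of $\partial M_1$. Let $n=n(N)$. For all $k,l\geq1$ there are $K_1,\dots,K_l\in\Knots(M)$ such that
\begin{enumerate}
\item $K_1\approx_kK_2\approx_k\dots\approx_kK_l$,
\item the points $\ev_n(K_i)$ lie in $l$ different components of $\T_n(M)$.
\end{enumerate}
In particular, no two of these knots are $n$-equivalent, and $\pi_0\ev_n$ is not determined by Vassiliev invariants of any bounded type.
\end{theorem}

The basic case is $M_1=B^3$, so that $M$ is $N$ with a ball removed. Here $N$ may be a lens space, a homology sphere, a hyperbolic manifold or the solid torus. Closing up the knots gives a complete answer for \emph{round} knots $S^1\hookrightarrow N$.

\begin{cor}\label{cor:round}
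For round knots in a compact connected oriented $3$-manifold $N$ the following are equivalent.
\begin{enumerate}
\item The relations $\sim_n$ and $\approx_{n-1}$ coincide for every $n$.
\item For some $k$ the relation $\approx_k$ implies $\sim_9$.
\item $N$ is simply connected.
\end{enumerate}
Among closed oriented $3$-manifolds, the Gusarov--Habiro theorem therefore characterises $S^3$.
\end{cor}

Our knots are told apart by a single integer. For a link $L\subseteq S^3$ let $\Delta_n(L)\geq0$ be the greatest common divisor of all its Milnor numbers of length $\leq n$; see Lemma~\ref{lem:milnor}. Let $M^+$ be $M$ with an open exterior collar. Fix an arc $\alpha$ in this collar, parallel to an arc in $\partial M$, which joins the ends of $U$ smoothly. Call $K$ \emph{null} if its closure $\wh K=K\cup\alpha$ is null-homotopic.

By geometrisation, the universal cover of a closed oriented $3$-manifold embeds in $S^3$. As $M$ is a retract of its double, the same holds for the universal cover $\wt M^+$. We fix such an embedding. For a null knot $K$ the preimage of $\wh K$ in $\wt M^+$ consists of circles, and we define
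\[
\Delta_n(K)=\gcd\{\,\Delta_n(L)\mid L\text{ a finite sublink of the preimage of }\wh K\,\}.
\]

\begin{introthm}\label{thm:A}
Let $M=M_1\#N$ be as in Theorem~\ref{thm:long}.
\begin{enumerate}
\item For $n\geq2$ and a null knot $K$, the number $\Delta_n(K)$ depends only on $\pi_0\ev_n(K)$.
\item Let $n=n(N)$. For all $k,l$ there are null knots $K_1\approx_k\dots\approx_kK_l$ for which the numbers $\Delta_n(K_i)$ are pairwise different.
\end{enumerate}
\end{introthm}

\begin{proof}[Proof of Theorem~\ref{thm:long} and Corollary~\ref{cor:round} assuming Theorem~\ref{thm:A}]
The theorem is immediate, since $\pi_0\ev_n$ is an invariant of $n$-equivalence.

In the corollary, $(1)\Rightarrow(2)$ is clear. A simply connected $N$ is $S^3$ minus some balls. Removing balls affects neither knots nor the two relations, so $(3)\Rightarrow(1)$ is the Gusarov--Habiro theorem.

Now let $\pi_1N\neq1$ and $n=n(N)$. Let $M$ be the complement of a ball $B\subseteq N$, and embed $\wt M^+\subseteq\wt N\subseteq S^3$. Then $\Delta_n$ is an isotopy invariant of null-homotopic round knots in $N$. A round knot together with a clasper can be isotoped so that the knot is standard in $B$ and the clasper misses $B$. Hence $\Delta_n$ is invariant under $n$-equivalence of round knots, by Theorem~\ref{thm:A}(1). The closures of the knots in Theorem~\ref{thm:A}(2) are thus related by $\approx_k$ but not by $\sim_n$. Since $\sim_9$ implies $\sim_n$, statement (2) fails.
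\end{proof}

The idea behind Theorem~\ref{thm:A}(2) is as follows. In a punctured manifold a knot may be reopened at any point, so Vassiliev invariants cannot see conjugation of its Kontsevich integral. In the Kontsevich integral we may conjugate by a \emph{fractional} power of a grope. If the knot we start with is divisible enough, the result is again realised by a knot, up to any prescribed degree. Integral conjugation changes Milnor numbers only within their indeterminacy, but fractional conjugation moves them out of it.

\begin{remark}\label{rem:scope}
Suppose that both ends of $U$ lie on one boundary component, and fill in all other boundary spheres. By the prime decomposition and the Poincar\'e conjecture, Theorem~\ref{thm:long} applies unless the resulting manifold is irreducible.

We do not decide Problem~\ref{problem} for long knots in irreducible manifolds, nor the Gusarov--Habiro conjecture for string links, nor the conjecture of \cite{BCSS}. The knots $K_i$ depend on $k$, so we do not exhibit one pair on which all Vassiliev invariants agree. We also do not claim that $9$ is optimal.
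\end{remark}

\subsubsection*{The outline}
Section~\ref{sec:intermediate} discusses earlier work and reduces Theorem~\ref{thm:A} to Theorems~\ref{thm:B}, \ref{thm:C} and~\ref{thm:D}. Section~\ref{sec:prelim} treats decorated diagrams and the Kontsevich integral in a handlebody. The three theorems are proven in Sections~\ref{sec:conj}, \ref{sec:milnor} and~\ref{sec:tower} respectively.

\section{Intermediate results}\label{sec:intermediate}

\subsection{Brief overview of background}

\subsubsection*{Finite type theory}
Habiro observed that his theorem does not extend to links in $S^3$ \cite[\S7]{Ha}. For string links and homology cylinders it is conjectured to hold. There the equivalence classes form nilpotent groups. Massuyeau \cite{Ma} related the conjecture to the dimension subgroup problem, and proved for homology cylinders that \emph{some} bounded type always suffices. Theorem~\ref{thm:long} shows that even this weak form fails for knots.

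For knots in general $3$-manifolds, the lowest obstructions to grope cobordism were studied by Schneiderman \cite{Sc}. Eisermann \cite{Ei} found round knots in $S^1\times S^2$ which rational Vassiliev invariants do not separate; our results allow all coefficients. The indeterminacy of Milnor's invariants is a known obstacle to treating them as finite type invariants of links, and Mellor \cite{Me} deals with it by fixing the linking numbers.

Our main algebraic tool is the Kontsevich integral in a handlebody. It is due to Andersen, Mattes and Reshetikhin \cite{AMR}, and was developed by Lieberum \cite{Li} and by Habiro and Massuyeau \cite{HMy}. Lifting decorated diagrams to a covering space also appears in \cite{Li}.

\subsubsection*{Embedding calculus}
We use Goodwillie's punctured knots model, as in \cite{Ko}. Fix disjoint closed intervals $J_0,\dots,J_n$ in the interior of $I$. For $S\subseteq[n]=\{0,\dots,n\}$ let $I_S=I\setminus\bigcup_{i\in S}\operatorname{int}J_i$, and let $\mathcal E_S$ be the space of embeddings $I_S\hookrightarrow M$ equal to $U$ near $\partial I$. Then
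\[
\T_n(M)=\holim_{\emptyset\neq S\subseteq[n]}\mathcal E_S,
\]
and $\ev_n(K)$ consists of the constant families $K|_{I_S}$. Removing the closed intervals instead gives an equivalent model.

Kosanovi\'c \cite{Ko} proved that $\pi_0\ev_n$ is surjective for every $M$. Jin \cite{Ji} showed, by relating the embedding tower to the Goodwillie calculus of complements, that the tower of string links detects Milnor invariants. Section~\ref{sec:tower} uses the same idea of passing to complements, with an independent proof suited to closed links in a covering space.

\subsection{Conjugate diagrams give indistinguishable knots}
Let $N^\circ=N\setminus\operatorname{int}B$ for a ball $B$. We view $M$ as the boundary connected sum of $M_1$ and $N^\circ$, formed along a disc in $\partial B$. We may assume that the ends of $U$ lie in another disc $D\subseteq\partial B$, and that $\alpha$ and $U$ are small arcs parallel to an arc in $D$. Put $\pi=\pi_1M$; it contains $\pi_1N$.

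Given $g,h\in\pi_1N$, choose a genus two handlebody $V\subseteq N^\circ$ which meets the boundary in $D$, such that the generators $x,y$ of the free group $F=\pi_1V$ map to $g,h$. Let $\KK_0(V)$ be the set of isotopy classes of null long knots in $V$. In Section~\ref{sec:prelim} we recall the graded Hopf algebra $\A$ over $\Q$ of $F$-decorated chord diagrams on $I$, and the Kontsevich integral $Z\colon\KK_0(V)\to\wh\A$ with values in its completion. Put $\nu=Z(U)$.

A statement holds \emph{for all sufficiently divisible $q$} if it holds for all positive multiples of some integer.

\begin{introthm}\label{thm:B}
Let $\xi_1,\dots,\xi_l\in\wh\A$ be mutually conjugate primitive elements, and let $k\geq1$. For all sufficiently divisible $q$ there are $K_1,\dots,K_l\in\KK_0(V)$ such that
\[
Z(K_i)=\nu\exp(q\xi_i)\ \text{ in degrees}\leq k,\qquad\text{and}\qquad K_1\approx_k\dots\approx_kK_l\ \text{ in }M.
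\]
\end{introthm}

\subsection{Milnor numbers of the lifts see a commutator}
Let $Q\subseteq\pi$ be finite. In Section~\ref{sec:milnor} we associate to $K\in\KK_0(V)$ a string link $L_Q(K)$, whose closure consists of the lifts of $\wh K$ indexed by $Q$. A \emph{lifted Milnor number} is a function $\KK_0(V)\to\Z$ which assigns to $K$ a given Milnor number of $L_Q(K)$, for a given $Q$. Thus $\Delta_n(K)$ is the greatest common divisor of all lifted Milnor numbers of $K$ of length $\leq n$.

\begin{introthm}\label{thm:C}
Every lifted Milnor number of length $d+1$ is of type $\leq d$ and vanishes on $U$.

Let $n=n(N)$. For a suitable choice of $g,h$ there are homogeneous primitive elements $a,b\in\A$ with $\deg a+\deg b=n-1$, and a lifted Milnor number $\mu_0$ of length $n$, such that the symbol of $\mu_0$ is non-zero on $[b,a]$.
\end{introthm}

\subsection{Link groups are detected in the Taylor tower}
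For a null knot $K$ in $M$ let $G_Q(K)$ be the group of the link in $S^3$ formed by the lifts of $\wh K$ indexed by $Q$. We write $\gamma_1G=G$ and $\gamma_{j+1}G=[G,\gamma_jG]$.

\begin{introthm}\label{thm:D}
Let $n\geq2$. If $K,K'$ are null and $\pi_0\ev_n(K)=\pi_0\ev_n(K')$, then for every finite $Q\subseteq\pi$
\[
G_Q(K)/\gamma_{n+1}\cong G_Q(K')/\gamma_{n+1}.
\]
Consequently, $\Delta_n(K)=\Delta_n(K')$.
\end{introthm}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (1) is contained in Theorem~\ref{thm:D}. For (2) we may assume $k\geq n-1$. Take $V,a,b,\mu_0$ from Theorem~\ref{thm:C}.

Let $\Lambda\subseteq\A_{\leq n-1}$ be the $\Z$-span of the truncations of all $Z(K)$. By Proposition~\ref{prop:Z}, $\Lambda$ spans $\A_{\leq n-1}$ over $\Q$, and each lifted Milnor number $\mu$ of length $\leq n$ equals $w_\mu\circ Z$ for a linear map $w_\mu\colon\A_{\leq n-1}\to\Q$. We have $w_\mu(\Lambda)\subseteq\Z$, $w_\mu(\nu)=0$ and $w_{\mu_0}([b,a])\neq0$.

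Choose a prime $p$ such that $w_{\mu_0}([b,a])$ is a unit in $\Z_{(p)}$, and such that the finitely many elements $[b,a]$ and $\nu a^j/j!$, for $1\leq j<n$, lie in $\Z_{(p)}\Lambda$. All but finitely many primes will do. Put
\[
\xi_i=\exp(p^{-i}b)\,a\,\exp(-p^{-i}b),\qquad 1\leq i\leq l,
\]
and let $q$ and $K_1\approx_k\dots\approx_kK_l$ be given by Theorem~\ref{thm:B}. Since $[b,a]$ has degree $n-1$, we have
\[
Z(K_i)=\nu\exp(qa)+qp^{-i}[b,a]\quad\text{in degrees}\leq n-1.
\]
Therefore, for every lifted Milnor number $\mu$ of length $\leq n$,
\begin{equation}\label{eq:mu}
\mu(K_i)\in qp^{-i}\,w_\mu([b,a])+q\Z_{(p)}.
\end{equation}
All these numbers have $p$-adic valuation at least $v_p(q)-i$, with equality for $\mu=\mu_0$. Hence $v_p(\Delta_n(K_i))=v_p(q)-i$.
\end{proof}

\subsection{A further consequence}

\begin{cor}
For all $k,l$ there are $l$ three-component links in $S^3$ which share all Vassiliev invariants of type $\leq k$, and no two of which are link homotopic.
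\end{cor}

\begin{proof}
Take any $N$ with $n(N)=3$. In Section~\ref{subsec:n3} the invariant $\mu_0$ is the triple linking number of $L_Q$ for a set $Q$ with three elements. Consider the closures of the $L_Q(K_i)$. They are related by $\approx_k$, since passing to lifts preserves the Vassiliev filtration (see the proof of Lemma~\ref{lem:symbol}). By \eqref{eq:mu}, the greatest common divisor of the three linking numbers and the triple linking number has valuation $v_p(q)-i$. This divisor is a link homotopy invariant.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Decorated diagrams and trees}
We refer to \cite{BN1} for ordinary chord and Jacobi diagrams.

\begin{defn}
A \textsf{decorated chord diagram} on $I$ or $S^1$ is a chord diagram in which each end of each chord has a \textsf{label} in $F$. Multiplying both labels of one chord on the left by the same element does not change the diagram. We impose two relations.
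\begin{itemize}
\item[(4T)] The four-term relation, in which each of the three arcs involved has a label, and each end of the two varying chords takes the label of its arc.
\item[(1T)] A diagram vanishes if it has a chord whose ends are adjacent and equally labelled.
\end{itemize}
The resulting graded $\Q$-vector spaces are $\A$ for $I$, and $\A^\circ$ for $S^1$.
\end{defn}

Concatenation and splitting the set of chords make $\A$ a connected cocommutative Hopf algebra. Joining the ends of $I$ gives $\cl\colon\A\to\A^\circ$, and clearly
\begin{equation}\label{eq:trace}
\cl(D_1D_2)=\cl(D_2D_1).
\end{equation}

Suppose we are given disjoint labelled subintervals of the skeleton, and a decorated diagram on their complement. We can \textsf{insert} an ordinary chord diagram on these subintervals, giving each chord end the label of its interval. Insertion takes the ordinary 4T and 1T relations to decorated ones. So every identity between ordinary diagrams gives an identity between decorated diagrams.

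A \textsf{decorated tree} of degree $j$ is a vertex-oriented uni-trivalent tree whose $j+1$ leaves are attached to distinct points of $I$ and labelled by $F$, up to a common left factor. Put each leaf on its own small interval. By the STU relation, the tree is then an iterated commutator of chords between these intervals. Inserting it gives a primitive element of $\A$. A forest, that is, a disjoint union of such trees, gives an element of $\A$ in the same way.

\begin{lemma}\label{lem:trees}
\begin{enumerate}
\item A diagram all of whose labels are $1$ is central in $\A$.
\item Decorated trees span the primitive elements of $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For ordinary diagrams on two intervals, a diagram on the first interval commutes with the chord joining the two. Insert this identity with labels $(1,\ell)$. It shows that the given diagram slides past an end of any decorated chord, because we may normalise the label of that end to be $1$.

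(2) Suppose that two adjacent leaves of a forest belong to different trees. We may normalise the labels so that these two leaves have the same label. By the ordinary STU relation, interchanging them changes the forest by the forest in which the two trees are merged into one. It follows that the commutator of two trees is a sum of trees. It also follows that a forest equals the product of its trees, modulo forests with fewer trees.

So the span $\mathfrak t$ of trees is a Lie subalgebra of the primitives which generates the algebra $\A$. By the Milnor--Moore theorem, $\A$ is the enveloping algebra of its primitives. By the Poincar\'e--Birkhoff--Witt theorem, no proper Lie subalgebra of the primitives generates it.
\end{proof}

\subsection{The Kontsevich integral in a handlebody}
We need the construction of \cite{AMR,Li,HMy} for long knots and for round knots with a chosen lift, so we recall it in this form.

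The union $V\cup B\subseteq N$ is again a handlebody with fundamental group $F$. A \textsf{marked knot} is a null-homotopic oriented round knot in $V\cup B$, together with a lift to the universal cover. Let $\KK^\circ(V)$ be the set of isotopy classes of marked knots. For $K\in\KK_0(V)$ we close up inside $B$, and mark $\wh K$ by the lift which passes through a fixed lift of $B$.

Write $V\cup B$ as a cube $C\supseteq B\cup U$ with two handles attached on top. Let $\wt C$ be the lift of $C$ containing the fixed lift of $B$. If $\wt K$ is the chosen lift and $K(s)\in C$, the \textsf{label} $\ell(s)\in F$ is defined by
\begin{equation}\label{eq:label}
\ell(s)\cdot\wt K(s)\in\wt C.
\end{equation}
We extend labels over each handle from its left foot. Crossing the right foot of a handle multiplies all labels on the left by one and the same element. Hence a singular knot has a well-defined decorated chord diagram.

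\begin{prop}\label{prop:Z}
There are maps $Z\colon\KK_0(V)\to\wh\A$ and $Z^\circ\colon\KK^\circ(V)\to\wh{\A^\circ}$ with the following properties.
\begin{enumerate}
\item $Z(K)$ is grouplike, $\nu=Z(U)$ is central, and $Z^\circ(\wh K)=\cl Z(K)$.
\item The value on the resolution of a singular knot is its decorated chord diagram, plus terms of higher degree.
\item For every $k$ they induce isomorphisms
\[
\big(\Z[\KK_0(V)]/\VV_{k+1}\big)\otimes\Q\cong\A_{\leq k},\qquad
\big(\Z[\KK^\circ(V)]/\VV_{k+1}\big)\otimes\Q\cong\A^\circ_{\leq k}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use the ordinary Kontsevich integral of unframed parenthesised tangles, defined with a rational associator \cite{LM}. It is a grouplike isotopy invariant which respects composition and juxtaposition, and it has the undecorated form of property (2).

A marked knot transverse to the feet of the handles is a composite of a tangle in $C$ and two juxtaposed tangles in the handles. Parenthesise the points in each foot, and use a fixed parenthesisation $((\bullet\bullet)(\bullet\bullet))$ of the four feet. Compose the ordinary integrals of the three tangles, giving every chord end the label of the arc on which it lies. This defines $Z^\circ$. For a long knot, let $Z(K)$ be the same expression for $\wh K$, with the skeleton cut at $K(0)$ and with the closing arc treated as a separate factor.

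Two presentations of the same knot are related by isotopies within the three pieces, and by moving an elementary tangle or a change of parentheses across one foot. The former do not change the three integrals. For the latter, the integral of the tangle being moved has no chords ending on strands outside it. The labels of its own strands are either unchanged or all multiplied on the left by the same element. So the decorated diagrams do not change, and $Z,Z^\circ$ are well defined.

Properties (1) and (2) are inherited from the ordinary integral. The element $\nu$ is central by Lemma~\ref{lem:trees}(1), since $U\subseteq C$.

For (3), note that every decorated chord diagram of degree $j$ is the diagram of a singular knot. Two singular knots with the same diagram are homotopic as maps of the underlying graph, compatibly with the lifts. Indeed, we can move the lifted double points to each other equivariantly, and then extend over the edges because the universal cover is simply connected. So the two singular knots differ by isotopies and crossing changes. The relations 4T and 1T come from the usual local relations in a ball. We obtain a surjection from the space of diagrams of degree $j$ onto $(\VV_j/\VV_{j+1})\otimes\Q$. By (2) the integral gives a left inverse to it. Thus the integral is an isomorphism on each graded piece, and (3) follows.
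\end{proof}

\section{Fractional conjugation}\label{sec:conj}

In this section we prove Theorem~\ref{thm:B}.

\subsection{Twist families}
Isotope $U$ within $V$, and choose disjoint boxes in the cube which it crosses in parallel, coherently oriented strands. Choose a pure braid $\beta_c$ for the $c$-th box, $1\leq c\leq r$. For $\m\in\Z^r$ let $K(\m)\in\KK_0(V)$ be obtained by inserting $\beta_c^{m_c}$ into the $c$-th box. We call this a \textsf{twist family}. Note that $K(0)=U$.

The ordinary integral of $\beta^m$ is the $m$-th power of a series with constant term $1$. Hence the part $z(\m)$ of $Z(K(\m))$ of degree $\leq k$ is a polynomial in $\m$, with values in a finite-dimensional subspace of $\A_{\leq k}$. We use this polynomial also for $\m\in\Q^r$. Its values remain grouplike up to degree $k$, since this is a polynomial identity which holds on $\Z^r$.

A twist family can be \textsf{enlarged by a decorated tree} $\tau$ of degree $j$, as follows. Choose $j+1$ points of the knot outside the boxes, corresponding in order to the leaves of $\tau$. Pull thin disjoint fingers from these points into a new box, avoiding the knot and the old boxes. Choose their homotopy classes so that the strands in the new box have the labels of the leaves. Write $\tau$ as an iterated commutator of chords, and put into the new box the corresponding iterated commutator $\beta$ of generators of the pure braid group.

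The integral of $\beta^m$ is $1+m\tau$ plus terms of higher degree. The finger moves are isotopies of every member of the old family. Therefore
\begin{equation}\label{eq:enlarge}
K(\m,0)=K(\m),\qquad z(\m,m)=z(\m)+m\tau+(\text{terms of degree}>j).
\end{equation}

\begin{lemma}\label{lem:realise}
For primitive elements $\xi_1,\dots,\xi_l\in\wh\A$ there are a twist family and polynomial maps $\m_i\colon\Q\to\Q^r$, with $\m_i(0)=0$, such that $z(\m_i(q))=\nu\exp(q\xi_i)$ in degrees $\leq k$.
\end{lemma}

\begin{proof}
We treat one $\xi=\xi_i$ at a time. By \eqref{eq:enlarge}, we may enlarge the family and extend the maps already found by zero. Start with $\m(q)=0$. Suppose that $\m(0)=0$ and that $z(\m(q))=\nu\exp(q\xi)$ in degrees $<j$, where $1\leq j\leq k$.

Both sides are grouplike, so the degree $j$ part of $\nu\exp(q\xi)-z(\m(q))$ is primitive for every $q$. It is a polynomial in $q$ which vanishes at $q=0$. By Lemma~\ref{lem:trees}(2) it is a finite sum $\sum_cf_c(q)\tau_c$, with trees $\tau_c$ of degree $j$ and $f_c\in q\Q[q]$. Enlarge the family by the trees $\tau_c$, and give the new parameters the values $f_c(q)$. By \eqref{eq:enlarge} the equality now holds in degrees $\leq j$.
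\end{proof}

\subsection{Reopening a knot}
The next lemma is the place where the sphere $\partial B$ is used.

\begin{lemma}\label{lem:open}
There is a map $\KK^\circ(V)\to\KK(M)$ which preserves the Vassiliev filtrations and sends $\wh K$ to $K$ for every $K\in\KK_0(V)$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the space of embeddings $f\colon S^1\hookrightarrow\operatorname{int}N$ together with a lift of $f(1)$ to $\wt N$. The unit derivative at $1$ is a fibration from $\mathcal R$ to the unit tangent bundle of $\operatorname{int}\wt N$. The base is connected and simply connected. The fibre is homotopy equivalent to $\Knots(N^\circ)$, by straightening a knot inside $B$. Hence closing up is a bijection $\KK(N^\circ)\to\pi_0\mathcal R$.

A parametrised marked knot defines a point of $\mathcal R$, as the marking provides a lift of $f(1)$. This point depends continuously on the parametrisation, and the space of oriented parametrisations is connected. We get maps
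\[
\KK^\circ(V)\longrightarrow\pi_0\mathcal R\cong\KK(N^\circ)\longrightarrow\KK(M),
\]
and the composite sends $\wh K$ to $K$.

Finally, a singular marked knot can be moved by an ambient isotopy of $N$ so that it is standard in $B$, with its chosen lift passing through the fixed lift of $B$. It then becomes the closure of a singular long knot with as many double points. So the filtration is preserved.
\end{proof}

\subsection{From rational to arbitrary coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take the twist family of Lemma~\ref{lem:realise}, and put $R=\Z[\KK(M)]/\VV_{k+1}$. For a pure braid $\beta$ and $m\in\Z$ we have
\[
\beta^m\equiv\sum_{j\leq k}\binom mj(\beta-1)^j\pmod{(\beta-1)^{k+1}}.
\]
Moreover, $(\beta-1)^j$ is an integral combination of resolutions of singular braids with $j$ double points. Hence in $R$
\begin{equation}\label{eq:binomial}
K(\m)-U=\sum_{0<j_1+\dots+j_r\leq k}\binom{m_1}{j_1}\cdots\binom{m_r}{j_r}\,D_{j_1,\dots,j_r},
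\end{equation}
for certain elements $D_{j_1,\dots,j_r}$ independent of $\m$. They generate a finitely generated subgroup $H\subseteq R$. Let $e$ be the exponent of its torsion subgroup, so that $eH$ is torsion-free.

Since $\m_i(0)=0$, for all sufficiently divisible $q$ every coordinate of every $\m_i(q)$ is an integer divisible by $e\cdot k!$. Put $K_i=K(\m_i(q))$. These knots have the required Kontsevich integrals. From \eqref{eq:binomial} and $\binom mj=\frac mj\binom{m-1}{j-1}$ we get $K_i-U\in eH$. Thus
\[
K_i-K_{i'}\in eH.
\]

On the other hand, $\nu$ is central and the $\xi_i$ are conjugate. So by \eqref{eq:trace} the element $\cl(\nu\exp(q\xi_i))$ does not depend on $i$. It equals $Z^\circ(\wh K_i)$ in degrees $\leq k$. By Proposition~\ref{prop:Z}(3) the difference $\wh K_i-\wh K_{i'}$ is torsion modulo $\VV_{k+1}$. By Lemma~\ref{lem:open} the element $K_i-K_{i'}\in R$ is torsion as well. It lies in the torsion-free group $eH$, so it is zero.
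\end{proof}

\section{Milnor numbers of the lifts}\label{sec:milnor}

In this section we prove Theorem~\ref{thm:C}.

\subsection{The symbols}
Let $L$ be a string link with strands indexed by $Q$. Its Milnor number $\mu(u_1\dots u_d\,u)$, of length $d+1\geq2$, is the coefficient of $X_{u_1}\cdots X_{u_d}$ in the Magnus expansion of the zero-framed longitude of the strand $u$. It is an invariant of type $\leq d$ \cite{BN2,Lin}.

Its symbol on a tree $T$ of degree $d$ is known \cite{HMb}. For a leaf $v$, let $T_v$ be the Lie monomial in the $X_{u'}$ obtained by rooting $T$ at $v$. Up to a sign depending only on $d$, the symbol is the coefficient of $X_{u_1}\cdots X_{u_d}$ in
\begin{equation}\label{eq:eta}
\eta_u(T)=\sum_{v\text{ on the strand }u}T_v.
\end{equation}
In particular, it does not depend on the order of the leaves along the strands.

Fix a lift $\wt\alpha\subseteq\wt M^+$, next to the fixed lift of the cube. For a null knot $K$, let $\wt K$ be the lift which has the same ends as $\wt\alpha$. The lift of $\wh K$ \emph{indexed by} $u\in\pi$ is $u(\wt K\cup\wt\alpha)$.

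Let $Q\subseteq\pi$ be finite. The preimage of $V$ is a neighbourhood of a graph, so its complement in $\wt M^+$ is connected. In this complement join the midpoints of the arcs $u\wt\alpha$, $u\in Q$, by an embedded tree. Remove from $S^3$ a thin ball around this tree. For each $K\in\KK_0(V)$ what remains of the lifts indexed by $Q$ is a string link $L_Q(K)$, whose closure is the union of these lifts. All choices are made once, independently of $K$.

Write $\ell\mapsto\bar\ell$ for the map $F\to\pi$. A \textsf{lift} of a chord with labels $(\ell,\ell')$ is a chord joining the corresponding points of the strands $v\bar\ell$ and $v\bar\ell'$, for some $v\in\pi$ such that both belong to $Q$. For a decorated chord diagram $E$, let $\lambda_Q(E)$ be the sum over all ways to choose one lift of each chord. This is a finite sum of ordinary diagrams on $Q$ strands, and $\lambda_Q(E_1E_2)=\lambda_Q(E_1)\lambda_Q(E_2)$.

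\begin{lemma}\label{lem:symbol}
Let $\mu$ be a Milnor number of length $d+1$, with symbol $W$. Then $\mu\circ L_Q$ vanishes on $U$, is of type $\leq d$, and has symbol $W\circ\lambda_Q$.

If $\tau$ is a decorated tree with labels $\ell_0,\dots,\ell_j$, then $\lambda_Q(\tau)$ is the sum of the copies of $\tau$ with leaves on the strands $v\bar\ell_0,\dots,v\bar\ell_j$, over all $v\in\pi$ for which these belong to $Q$.
\end{lemma}

\begin{proof}
The closure of $L_Q(U)$ is an unlink, so all its Milnor numbers vanish.

By \eqref{eq:label}, the double points of $L_Q(K)$ lying over a given double point of a singular knot $K$ correspond to the lifts of its chord. Resolving the given double point resolves all of them, with the same sign. We may switch them from negative to positive one at a time. This writes the resolution of a singular knot with $j$ double points as a sum of resolutions of singular string links with $j$ double points, one for each term of $\lambda_Q$. The claims about type and symbol follow.

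Write $\tau$ as an iterated commutator of chords between small intervals around its leaves. Then $\lambda_Q(\tau)$ is the same commutator of the sums of lifts of these chords. Lifts belonging to different $v$ lie on disjoint intervals of the strands, so they commute. Only the terms in which all chords use the same $v$ survive.
\end{proof}

This proves the first part of Theorem~\ref{thm:C}. For the second we need trees $a,b$ such that some Milnor symbol is non-zero on $\lambda_Q([b,a])=[\lambda_Qb,\lambda_Qa]$.

\subsection{The case $n=3$}\label{subsec:n3}
We choose $g,h\in\pi_1N$ so that $1,g,h$ are distinct and the three sets
\[
\{g^{\pm1}\},\qquad\{h^{\pm1}\},\qquad\{(g^{-1}h)^{\pm1}\}
\]
are disjoint. If $\pi_1N$ is cyclic with a generator $t$, whose order is then infinite or at least $6$, take $g=t$ and $h=t^3$. Otherwise $\pi_1N$, being finitely generated, contains a non-cyclic subgroup $\langle g,h\rangle$. Any failure of our conditions would make this subgroup cyclic.

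Let $Q=\{1,g,h\}$, and let $a$ and $b$ be the single chords with labels $(1,x)$ and $(1,y)$. Denote by $t_{u,u'}$ the chord between the strands $u$ and $u'$. By the choice of $g$ and $h$,
\[
\lambda_Qa=\varepsilon\,t_{1,g},\qquad\lambda_Qb=\varepsilon'\,t_{1,h},
\]
where $\varepsilon,\varepsilon'\in\{1,2\}$; the value $2$ occurs for an element of order two. The commutator $[t_{1,h},t_{1,g}]$ is the tripod with one leaf on each strand, and $\eta_1$ of it is $\pm[X_g,X_h]\neq0$. So we can take for $\mu_0$ the triple linking number of $L_Q$.

\subsection{The case $n=9$}
This argument works for any $g\neq1$, with $h$ arbitrary. Let $Q=\{1,g\}$. Call the strands $1$ and $g$, and their Magnus variables, $X$ and $Y$. Put $Y_j=\ad_X^jY$.

Let $T_j$ be the tree consisting of a path with two end leaves on $Y$, to which $j$ leaves on $X$ are attached. For even $j$, rooting it at either end gives $Y_j$. Let $a$ and $b$ be decorated trees of the shapes $T_2$ and $T_4$, with label $1$ in place of $X$ and label $x$ in place of $Y$. Their leaves may be in any order. Their degrees are $3$ and $5$, which add up to $n-1=8$.

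If $g^2\neq1$, then $\lambda_Qa=T_2$ and $\lambda_Qb=T_4$ by Lemma~\ref{lem:symbol}. If $g^2=1$, we must add to each the tree with $X$ and $Y$ interchanged. The tree $T_2$ consists of two copies of $[X,Y]$ joined at their roots, up to sign. So the interchange does not affect it, apart from the order of the leaves. The interchanged $T_4$ has four leaves on $Y$.

By STU, the commutator of two trees is the sum of all ways to merge a leaf of the first with a leaf of the second on the same strand. Consider Milnor numbers with exactly three indices equal to $Y$. These see only trees with three leaves on $Y$. Such trees arise only by merging a $Y$-leaf of $T_4$ with a $Y$-leaf of $T_2$. The four ways of doing so all give the tree $T$ which has a central vertex with the three branches $Y_0,Y_4,Y_2$. So the relevant part of $[\lambda_Qb,\lambda_Qa]$ is $\pm4T$, or $\pm8T$ if $g^2=1$.

Rooting $T$ at its three $Y$-leaves gives
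\[
\eta_Y(T)=[Y_4,Y_2]+\ad_X^4[Y_2,Y_0]+\ad_X^2[Y_0,Y_4].
\]
The products $Y_iY_j$ are linearly independent in the tensor algebra. By the Leibniz rule the coefficient of $Y_5Y_1$ here is $0+4-2=2$. Thus $\eta_Y(T)\neq0$, and by \eqref{eq:eta} some Milnor symbol of length $9$, with three indices equal to $Y$, is non-zero on $T$. This finishes the proof of Theorem~\ref{thm:C}.\qed

\section{Link groups and punctured knots}\label{sec:tower}

In this section we prove Theorem~\ref{thm:D}.

\subsection{The divisor of the Milnor numbers}

\begin{lemma}\label{lem:milnor}
Let $L\subseteq S^3$ be the closure of a string link with $m$ strands, and let $G$ be its group. The greatest common divisor $\Delta_n(L)$ of the Milnor numbers of length $\leq n$ of the string link depends only on the isomorphism class of $G/\gamma_{n+1}$.
\end{lemma}

\begin{proof}
By Milnor's theorem \cite[Thm.~4]{Mi}, $G/\gamma_{n+1}$ is the quotient of the free nilpotent group of class $n$ on meridians $y_1,\dots,y_m$ by the relations $[y_j,l_j]=1$, where $l_j$ are the longitudes. For $r\geq1$ let $P_r$ be the group of elements with constant term $1$ in
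\[
(\Z/r)\langle X_1,\dots,X_m\rangle/(\text{degree}>n).
\]
It is finite and nilpotent of class $\leq n$. We claim that $r$ divides $\Delta_n(L)$ if and only if $|\Hom(G,P_r)|=|P_r|^m$. This proves the lemma.

If $r\mid\Delta_n(L)$, then any assignment of elements of $P_r$ to the $y_j$ sends each $l_j$ to $1$ plus terms of degree $n$. This element is central, so every assignment defines a homomorphism.

Conversely, suppose that $y_j\mapsto1+X_j$ defines a homomorphism. Then, modulo $r$, each homogeneous part of degree $1\leq d<n$ of the expansion of $l_j$ commutes with $X_j$. So it is a multiple of $X_j^d$. The coefficient of $X_j^d$ is zero, because $l_j$ has exponent sum zero in $y_j$. Hence $r\mid\Delta_n(L)$.
\end{proof}

\subsection{Strongly cocartesian cubes}
The following lemma rests on the classical fact that the lower central quotients of Kan's loop group are polynomial functors; compare \cite{BD}.

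\begin{lemma}\label{lem:cube}
Let $(C_S)_{S\subseteq[n]}$ be a strongly cocartesian cube of connected based spaces, in which every map $C_\emptyset\to C_{\{i\}}$ is surjective on $\pi_1$. Then $H=\holim_{S\neq\emptyset}C_S$ is connected, and
\[
\pi_1C_\emptyset/\gamma_{n+1}\cong\pi_1H/\gamma_{n+1}.
\]
\end{lemma}

\begin{proof}
By the higher Blakers--Massey theorem \cite[Thm.~2.3]{Go}, a strongly cocartesian $(n+1)$-cube whose initial maps are $k_i$-connected is $(\sum k_i-n)$-cartesian. Here all $k_i=1$. So $H$ is connected and $\pi_1C_\emptyset\to\pi_1H$ is surjective. It remains to show that the kernel lies in $\gamma_{n+1}$.

Model the cube by reduced simplicial sets, so that the maps $C_\emptyset\to C_{\{i\}}$ are injective and each $C_S$ is the pushout of those with $i\in S$. Let $G_S$ be Kan's loop group of $C_S$. In each simplicial degree it is free on a set of the form $E\sqcup\bigsqcup_{i\in S}E_i$. Thus $A_S=\gamma_jG_S/\gamma_{j+1}G_S$ is the degree $j$ part of the free Lie ring on that set.

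In a fixed simplicial degree, split this group according to the set $S'$ of those $i$ for which a letter from $E_i$ occurs. If $j\leq n$, then $S'\neq[n]$, and the corresponding summand of the cube $A_\bullet$ is constant in any direction $i\notin S'$. Hence the total complex of $A_\bullet$ is exact in each simplicial degree. It follows that the cube of classifying spaces $\overline WA_\bullet$ is homotopy cartesian.

By induction over the fibrations
\[
\overline WA_S\longrightarrow\overline W(G_S/\gamma_{j+1})\longrightarrow\overline W(G_S/\gamma_j),
\]
the cube $\overline W(G_\bullet/\gamma_{n+1})$ is homotopy cartesian too. We obtain maps
\[
C_\emptyset\longrightarrow H\longrightarrow\holim_{S\neq\emptyset}\overline W(G_S/\gamma_{n+1})\simeq\overline W(G_\emptyset/\gamma_{n+1}).
\]
On fundamental groups the composite is the projection $\pi_1C_\emptyset\to\pi_1C_\emptyset/\gamma_{n+1}$. This proves the claim about the kernel.
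\end{proof}

\subsection{A fibration over the Taylor stage}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
For $S\neq\emptyset$ let $\wt{\mathcal E}_S$ be the space of maps $\tilde f\colon I_S\to\wt M$ which equal $\wt U$ near $\partial I$ and project to an element of $\mathcal E_S$. This is a covering space of $\mathcal E_S$. For each $\tilde f$ the set
\[
A(\tilde f)=\bigcup_{u\in Q}u\big(\tilde f(I_S)\cup\wt\alpha\big)\subseteq S^3
\]
is a finite disjoint union of compact arcs. Let $\mathcal C_S$ be the space of pairs $(\tilde f,z)$ with $z\in S^3\setminus A(\tilde f)$. By the isotopy extension theorem $\mathcal C_S\to\wt{\mathcal E}_S$ is a fibre bundle, so $\mathcal C_S\to\mathcal E_S$ is a Serre fibration.

Restricting $\tilde f$ makes $A(\tilde f)$ smaller, so these fibrations form a map of punctured cubes. Hence
\begin{equation}\label{eq:fibration}
\holim_{S\neq\emptyset}\mathcal C_S\longrightarrow\holim_{S\neq\emptyset}\mathcal E_S=\T_n(M)
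\end{equation}
is a Serre fibration. Its fibre over $\ev_n(K)$ is the homotopy limit of the fibres over the points $K|_{I_S}$.

The fibre of $\mathcal C_S$ over $K|_{I_S}$ is a disjoint union indexed by the lifts of $K|_{I_S}$ in $\wt{\mathcal E}_S$. So the homotopy limit is a disjoint union indexed by compatible systems of such lifts. For $S=\{i\}$ the lift is determined by the boundary condition, so there is at most one system. If $K$ is null, the restrictions of $\wt K$ form one. The fibre of \eqref{eq:fibration} over $\ev_n(K)$ is therefore
\[
H(K)=\holim_{S\neq\emptyset}C_S,\qquad C_S=S^3\setminus A(\wt K|_{I_S}).
\]

For $S=\emptyset$ the same formula defines the complement $C_\emptyset$ of the lifts of $\wh K$ indexed by $Q$, whose fundamental group is $G_Q(K)$. The $C_S$ are connected open subsets of $S^3$, with
\[
C_{S\cup S'}=C_S\cup C_{S'},\qquad C_{S\cap S'}=C_S\cap C_{S'}.
\]
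So they form a strongly cocartesian cube. For $S\neq\emptyset$ the space $C_S$ is the complement of disjoint arcs, hence simply connected. Lemma~\ref{lem:cube} shows that $H(K)$ is connected and
\[
\pi_1H(K)/\gamma_{n+1}\cong G_Q(K)/\gamma_{n+1}.
\]

If $\ev_n(K)$ and $\ev_n(K')$ lie in the same path component, then the fibres $H(K)$ and $H(K')$ of \eqref{eq:fibration} are weakly equivalent. This gives the first claim of the theorem. The second follows from Lemma~\ref{lem:milnor}, by taking the greatest common divisor over all $Q$.
\end{proof}

\end{document}
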